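# Torsion explosion in bounded rank: Fibonacci numbers in type $\tilde D_5$ and binomial sums in type $\tilde A_5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every prime $p>7$ dividing the Fibonacci number $F_n$ is exceptional for the $p$-Kazhdan–Lusztig basis of one fixed affine Weyl group, that of type $\tilde D_5$, at an element of length $40n+20$. Hence, if there are infinitely many Fibonacci primes, exceptional primes grow exponentially with the length, and the characters of tilting modules for $\mathrm{Spin}_{10}$ leave the quantum ones at height $O(p\log p)$ for infinitely many $p$. We prove a parallel divisibility theorem for $SL_6$, which concerns the multiplicity of the trivial module in Specht modules with at most six rows.

## 1 Introduction

**§1.1. Motivation.** Let $b_w$ and ${}^pb_w$ be the Kazhdan–Lusztig and $p$-Kazhdan–Lusztig bases of an affine Hecke algebra. Call $p$ *exceptional* for $w$ if ${}^pb_w\ne b_w$. Each $w$ has finitely many exceptional primes, and in type $\tilde A_1$ they are smaller than $\ell(w)$. Lobos, Plaza and Ryom-Hansen [LPR] described the Soergel calculus of that type through the nil-blob algebra, and proposed its higher rank analogues as a route to the $p$-Kazhdan–Lusztig basis. Any such route must produce the exceptional primes. We ask what these primes can be when the group is fixed and the length grows.

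The question has a direct meaning in representation theory. Let $T(\mu)$ be an indecomposable tilting module for a reductive group in characteristic $p$. We say that it has *quantum character* if its character equals that of the tilting module $T_q(\mu)$ for the quantum group at a complex $p$-th root of unity. Its *height* is $\langle\mu+\rho,\alpha_0^\vee\rangle$.

For a fixed group and a fixed $C$, all tilting modules of height at most $Cp$ have quantum character once $p$ is large. Andersen [An] conjectured this up to height $p^2$, and his conjecture is the first step in the philosophy of generations of Lusztig and Williamson [LW]. Elias and Hazi [EH] report counterexamples to that bound, due to Speyer and Williamson, the simplest being for $SL_4$; see also [Sp]. They observe that these counterexamples appear to have no arithmetic component.

This contrasts with Williamson's torsion explosion [Wi], where prime divisors of Fibonacci numbers are exceptional for symmetric groups. There the rank has to grow with the prime, so nothing follows for a fixed group and large $p$. We show that the same arithmetic is present inside a single affine Weyl group.

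**§1.2. Primes.** Let $F_1=F_2=1,F_3=2,\dots$ be the Fibonacci numbers. Recall that $F_n$ divides $F_{5n}$.

**Theorem 1.1.** *Let $p>7$ be a prime dividing $F_{5n}$, and put $m=4n+3$. Then the tilting module $T((pm-8)\varpi_5)$ for $\mathrm{Spin}_{10}$, of height $pm-1$, does not have quantum character. Moreover, $p$ is exceptional for an element of length $40n+20$ in type $\tilde D_5$.*

For instance, $F_{35}=5\cdot13\cdot141961$, so $141961$ is exceptional in length $300$. The prime $F_{47}=2971215073$ is exceptional in length $1900$.

Let $\beta(L)$ be the largest prime that is exceptional for an element of length at most $L$ in type $\tilde D_5$. Let $P(n)$ be the largest prime factor of $F_n$.

**Corollary 1.2.**

**a)** *We have $\beta(L)/L\to\infty$.*

**b)** *If $\beta(L)=O(L^A)$, then $P(n)=O(n^A)$. If, for some $\varepsilon>0$ and all large $p$, every tilting module for $\mathrm{Spin}_{10}$ of height at most $p^{1+\varepsilon}$ has quantum character, then $P(n)=O(n^{1/\varepsilon})$.*

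**c)** *Suppose that infinitely many Fibonacci numbers are prime. Then $\beta(L)>e^{L/84}$ for infinitely many $L$. Furthermore, for infinitely many $p$, some tilting module for $\mathrm{Spin}_{10}$ of height less than $9p\log p$ does not have quantum character.*

The height in c) is within a logarithm of the range $Cp$ recalled above. Only c) is conditional. We do not prove unconditionally that $\beta$ is superpolynomial. By b), this would follow from any superpolynomial lower bound for $P(n)$ along a subsequence, and we know of no such bound.

In type $A$, Fibonacci numbers appear as leading coefficients. Define
$$
H_d(t):=(-1)^d\sum_{i+j=d}\left[\binom{t+i+1}{5i+3}\binom{t+j+1}{5j+3}-\binom{t+i+1}{5i+4}\binom{t+j+1}{5j+2}\right],\tag{1.1}
$$
where $i,j\ge0$.

**Theorem 1.3.** *The polynomial $H_d$ has degree $5d+6$ and leading coefficient $F_{5d+5}/(5d+6)!$. Let $t\ge 2d+3$ and $m=2t+4d+9$. Then $H_d(t)>0$, and for each prime $p>5$ dividing $H_d(t)$, the tilting module $T((pm-6)\varpi_1)$ for $SL_6$ does not have quantum character. Moreover, $p$ is exceptional for an element of length $5(m-1)$ in type $\tilde A_5$.*

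By Schur–Weyl duality [Do1, Do2], the conclusion has the following form for the symmetric group $\mathfrak S_{pm-6}$. Some Specht module with at most six rows contains the trivial module with a multiplicity different from the one for the Hecke algebra at a $p$-th root of unity. For example, $H_2(11)=2\cdot11\cdot17749$. So this happens for $p=17749$ in a block of weight $38$.

**§1.3. Structure of the paper.** In section 2 we show that decomposition numbers of perverse sheaves on the stack of bundles on $\mathbb P^1$ obstruct quantum characters. The main input is the Finkelberg–Mirković equivalence, proved by Bezrukavnikov and Riche [BR]. The pairing that we use is a form of the Radon transform of [BBM, Yu].

In section 3 we produce such decomposition numbers from counting problems. The sheaves are in the spirit of Laumon's Eisenstein series [La], and we borrow from Juteau [Ju] the idea of detecting decomposition numbers by Fourier transform.

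In section 4 the count is the degree of a space of rational curves in a Grassmannian. These degrees were computed by Ravi, Rosenthal and Wang [RRW], and they give Theorem 1.1. In section 5 we prove Theorem 1.3.

## 2 Tilting modules and bundles on $\mathbb P^1$

In this section we pass from tilting modules to geometry. Let $G$ be $GL_N(\mathbb C)$ or the connected group $GSO_{2v}(\mathbb C)$ of orthogonal similitudes. Let $\mathbf G$ be its dual group over $k=\overline{\mathbb F}_p$, with derived group $SL_N$ or $\mathrm{Spin}_{2v}$. We assume that $p$ exceeds the Coxeter number $h$.

Let $W=W_f\ltimes X$ be the extended affine Weyl group, where $X$ is the cocharacter lattice of $G$. Let $W^f$ be the set of shortest coset representatives for $W/W_f$. Each $y\in W^f$ gives a dominant weight $\mu_y=y^{-1}\cdot_p0$ of $\mathbf G$. It also gives an Iwahori orbit $j_y:\mathrm{Gr}_y\hookrightarrow\mathrm{Gr}$ in the affine Grassmannian of $G$, which is an affine space of dimension $\ell(y)$. Put
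$$
\Delta_y=j_{y!}k[\ell(y)],\qquad \nabla_y=j_{y*}k[\ell(y)],\qquad n_{y,x}=\sum_{w\in W_f}(-1)^{\ell(w)}P_{yw,x}(1).
$$
Let $\mathcal T_x$ be the indecomposable tilting perverse sheaf with support $\overline{\mathrm{Gr}}_x$. We use the following known results.

**Theorem 2.1.** *Let $x,y\in W^f$.*

**a)** [So] *We have $(T_q(\mu_x):\Delta_q(\mu_y))=n_{y,x}$.*

**b)** [AMRW] *The multiplicity $(T(\mu_x):\Delta(\mu_y))$ is given by the same alternating sum of $p$-Kazhdan–Lusztig polynomials. In particular, $T(\mu_x)$ has quantum character if ${}^pb_x=b_x$.*

**c)** [BR] *The extended principal block of $\mathbf G$ is equivalent to the category of Iwahori-constructible perverse $k$-sheaves on $\mathrm{Gr}$, with $L(\mu_y)$ corresponding to $IC(\mathrm{Gr}_y)$.*

Both categories in c) are highest weight categories for the Bruhat order. Hence
$$
(T(\mu_x):\Delta(\mu_y))=(\mathcal T_x:\Delta_y).\tag{2.1}
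$$
The setting of [BR] is étale. We pass to $\mathbb C$ by the usual comparison [BBD, §6.1].

For a dominant $\lambda\in X$, let $x_\lambda$ be the shortest element of $W_ft_\lambda W_f$. Let $2\rho_\lambda$ be the sum of the positive roots of $\mathbf G$ not orthogonal to $\lambda$. The lowest dominant alcove having $p\lambda-\rho$ as a vertex contains $p\lambda-2\rho_\lambda$. Thus $\mu_{x_\lambda}=p\lambda-2\rho_\lambda$, up to the action of $-w_0$. That action preserves the property of having quantum character, so we ignore it.

Let $\mathrm{Bun}$ be the stack of $G$-bundles on $\mathbb P^1$. Its points $\mathrm{Bun}_\nu$ are indexed by dominant $\nu\in X$. They have connected automorphism groups, and $\mathrm{Bun}_\nu$ has codimension $\ell(x_\nu)$. Gluing a lattice at $z=0$ to the trivial bundle on $\mathbb P^1\setminus\{0\}$ defines $u:\mathrm{Gr}\to\mathrm{Bun}$. The preimage of $\overline{\mathrm{Bun}}_\nu$ is the opposite Schubert variety of $x_\nu$, which meets $\mathrm{Gr}_y$ exactly when $y\ge x_\nu$.

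We fix $\lambda$ and put $x=x_\lambda$. We replace $\mathrm{Bun}$ by the open substack of finite type formed by those $\mathrm{Bun}_\nu$ whose closure contains $\mathrm{Bun}_\lambda$. It contains $u(\overline{\mathrm{Gr}}_x)$.

A complex $\mathcal G$ on $\mathrm{Bun}$ is called *perverse* if $f^*\mathcal G[\dim U]$ is perverse for smooth maps $f:U\to\mathrm{Bun}$. Over a field $\Lambda$, the simple perverse sheaves are the $IC_\nu^\Lambda$. The class of a complex in the Grothendieck group is determined by the Euler characteristics of its stalks. We write $\chi(\mathcal G,y)$ for the Euler characteristic at the image of the torus-fixed point of $\mathrm{Gr}_y$.

The *decomposition numbers* $d_{\nu\nu'}\ge0$ are the composition multiplicities of the perverse sheaf $k\otimes^L IC_\nu^{\mathbb Z}$. They satisfy $d_{\nu\nu}=1$ and
$$
\chi(IC_\nu^{\mathbb Q},y)=\sum_{\nu'}d_{\nu\nu'}\,\chi(IC_{\nu'}^k,y).\tag{2.2}
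$$
By Kashiwara and Tanisaki [KT, Theorem 1.3 and §2], the stalks of the rational intersection complexes of opposite Schubert varieties are given by the matrix inverse to $(n_{y,x})$, up to signs. In our notation,
$$
\sum_{y}(-1)^{\ell(y)}\chi(IC_\nu^{\mathbb Q},y)\,n_{y,x}=\delta_{\nu\lambda}.\tag{2.3}
$$

**Lemma 2.2.** *The restriction $u_y:\mathrm{Gr}_y\to\mathrm{Bun}$ of $u$ is smooth.*

*Proof.* At the image $\mathcal E$ of a point of $\mathrm{Gr}$, the space $H^1(\mathrm{ad}\,\mathcal E)$ is a quotient of $\mathfrak g((z))/\mathfrak g[z^{-1}]$. The Lie algebra of the Iwahori subgroup contains $z\mathfrak g[[z]]$, so it surjects onto this space. ∎

**Lemma 2.3.** *Let $\mathcal G$ be a perverse $k$-sheaf on $\mathrm{Bun}$. Then $\Phi(\mathcal G):=R\Gamma(\overline{\mathrm{Gr}}_x,\mathcal T_x\otimes u^*\mathcal G)$ is concentrated in degree zero, and*
$$
\dim\Phi(\mathcal G)=\sum_y(-1)^{\ell(y)}\chi(\mathcal G,y)\,(\mathcal T_x:\Delta_y).
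$$

*Proof.* By Lemma 2.2, $\mathcal G_y:=u_y^*\mathcal G[\ell(y)]$ is perverse. We claim that
$$
\Delta_y\otimes u^*\mathcal G=j_{y!}\mathcal G_y,\qquad\nabla_y\otimes u^*\mathcal G=j_{y*}\mathcal G_y.\tag{2.4}
$$
The first formula is the projection formula.

For the second, put $Y=\overline{\mathrm{Gr}}_x$, and let $J$ be a finite-dimensional quotient of the Iwahori subgroup through which it acts on $Y$. Consider
$$
f:J\times Y\to\mathrm{Bun}\times Y,\qquad(g,\xi)\mapsto(u(g\xi),\xi).
$$
Both sides are flat over $Y$, and $f$ is smooth on each fibre by Lemma 2.2. Hence $f$ is smooth. Since $\nabla_y$ is equivariant, the pullback of $\nabla_y\otimes u^*\mathcal G$ under the action map is $f^*(\mathcal G\boxtimes\nabla_y)$. By the Künneth formula and smooth base change, this is a $*$-extension from $J\times\mathrm{Gr}_y$. The action map is smooth and surjective, so (2.4) follows.

As $\mathrm{Gr}_y$ is affine, Artin vanishing places $R\Gamma_c(\mathcal G_y)$ in degrees $\ge0$ and $R\Gamma(\mathcal G_y)$ in degrees $\le0$. The sheaf $\mathcal T_x$ has a filtration by the $\Delta_y$ and another by the $\nabla_y$. Hence $\Phi(\mathcal G)$ lies in degree zero.

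Finally, the maximal torus and loop rotation preserve isomorphism classes of bundles, and together they have a single fixed point on $\mathrm{Gr}_y$. So $R\Gamma_c(\mathcal G_y)$ has Euler characteristic $(-1)^{\ell(y)}\chi(\mathcal G,y)$. Summing over the $\Delta$-filtration gives the formula. ∎

We arrive at the main result of this section.

**Theorem 2.4.** *Suppose that $d_{\nu\lambda}\ne0$ for some $\nu\ne\lambda$. Then $T(p\lambda-2\rho_\lambda)$ does not have quantum character, and $p$ is exceptional for $x_\lambda$.*

*Proof.* Only $y=x$ contributes to $\dim\Phi(IC_\lambda^k)$, which therefore equals $1$. By (2.2) and Lemma 2.3,
$$
\sum_y(-1)^{\ell(y)}\chi(IC_\nu^{\mathbb Q},y)\,(\mathcal T_x:\Delta_y)=\sum_{\nu'}d_{\nu\nu'}\dim\Phi(IC_{\nu'}^k)\ge d_{\nu\lambda}>0.
$$
If the character were quantum, then $(\mathcal T_x:\Delta_y)=n_{y,x}$ by (2.1) and Theorem 2.1 a). The left side would then vanish by (2.3). The last assertion follows from Theorem 2.1 b). ∎

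Removing a factor of length zero from $x_\lambda$ gives an element of the affine Weyl group proper, with the same length and the same exceptional primes.

## 3 A counting criterion

Here we show how a finite count of subsheaves yields the decomposition number required by Theorem 2.4. Let $V=\mathbb C^v$, let $m\ge2$ and put $a=m-2$. We treat two cases together.

| Case | $G$ | $V'$ | $\mathfrak n\subseteq V^*\otimes V'$ | $\varpi$ | $h$ |
|---|---|---|---|---|---|
| (D) | $GSO_{2v}$ | $V^*$ | $\Lambda^2V^*$ | $\varpi_v$ | $2v-2$ |
| (A) | $GL_{v+1}$ | $\mathbb C$ | $V^*$ | $\varpi_1$ | $v+1$ |

Let $\mathrm{Bun}_\lambda$ be the $G$-bundle with underlying vector bundle $V\otimes\mathcal O\oplus V'\otimes\mathcal O(-m)$. In case (D) its quadratic form takes values in $\mathcal O(-m)$, and both summands are isotropic. On the derived group of $\mathbf G$, up to a diagram automorphism, we have
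$$
\lambda=m\varpi,\qquad p\lambda-2\rho_\lambda=(pm-h)\varpi,\qquad \ell(x_\lambda)=(m-1)\dim\mathfrak n.\tag{3.1}
$$

The space $\mathfrak n$ is the abelian nilradical of a parabolic subalgebra. Hence $S:=\mathfrak n\otimes H^1(\mathcal O(-m))$ parametrizes a family of $G$-bundles, whose underlying vector bundles are extensions
$$
0\to V'\otimes\mathcal O(-m)\to\mathcal E_s\to V\otimes\mathcal O\to0.
$$
Let $\sigma:S\to\mathrm{Bun}$ be the classifying map. Its Kodaira–Spencer map at $0$ is an isomorphism, and $\mathcal E_{cs}\cong\mathcal E_s$ for $c\in\mathbb C^*$. It follows that $\sigma$ is smooth and that $\sigma^{-1}(\mathrm{Bun}_\lambda)=\{0\}$.

By Serre duality, $S^*=\mathfrak n^*\otimes H^0(\mathcal O(a))$.

**Definition 3.1.** For a subsheaf $\mathcal A\subseteq V\otimes\mathcal O$, let $N_{\mathcal A}$ be the kernel of the restriction map $S\to\mathrm{Ext}^1(\mathcal A,V'\otimes\mathcal O(-m))$.

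Again by Serre duality, the annihilator of this subspace is
$$
N_{\mathcal A}^\perp=\mathrm{im}\big(H^0(\mathcal A\otimes V'^*(a))\to S^*\big).\tag{3.2}
$$

Fix a rank $r$ and a degree $-t$ with $0\le t<m$. Let $Z$ be either the Quot scheme of all subsheaves of $V\otimes\mathcal O$ of this rank and degree, or its locally closed subset where the subsheaf has a prescribed isomorphism class. Let $\pi:\mathcal Y\to\mathrm{Bun}$ parametrize subsheaves of the same kind in the underlying vector bundle of a $G$-bundle. No isotropy condition is imposed.

**Lemma 3.2.** *The base change $\mathcal Y\times_{\mathrm{Bun}}S$ is homeomorphic over $S$ to $\{(s,\mathcal A)\in S\times Z: s\in N_{\mathcal A}\}$.*

*Proof.* Let $\mathcal A\subseteq\mathcal E_s$ have degree $-t$. Its image in $V\otimes\mathcal O$ has degree at most $0$, and a nonzero subsheaf of $V'\otimes\mathcal O(-m)$ has degree at most $-m$. Since $t<m$, the map $\mathcal A\to V\otimes\mathcal O$ is injective.

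Conversely, a subsheaf $\mathcal A\subseteq V\otimes\mathcal O$ of degree $-t$ lifts to $\mathcal E_s$ exactly when $s\in N_{\mathcal A}$. The lift is unique, because all summands of $\mathcal A$ have degree at least $-t>-m$.

For the full Quot schemes we have obtained a bijective morphism between varieties proper over $S$. It is therefore a homeomorphism, and it preserves the isomorphism class of $\mathcal A$. ∎

For $\phi\in S^*$, put $\Omega_\phi=\{\mathcal A\in Z:\phi\in N_{\mathcal A}^\perp\}$.

**Theorem 3.3.** *Let $Z_0\subseteq Z$ be an irreducible locally closed subset on which $\dim N_{\mathcal A}$ is constant. Suppose that, for general $\phi$, the set $\Omega_\phi$ is a finite subset of $Z_0$ with $e>0$ elements. If $p>h$ divides $e$, then $T((pm-h)\varpi)$ does not have quantum character, and $p$ is exceptional for an element of length $(m-1)\dim\mathfrak n$.*

*Proof.* For $\Lambda\in\{\mathbb Q,k\}$, let $\mathcal K_\Lambda=\pi_!\Lambda$. Its stalk Euler characteristics are those of the fibres of $\pi$, so they do not depend on $\Lambda$. By (2.2), the multiplicities in the Grothendieck group satisfy
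$$
[\mathcal K_k:IC_\lambda^k]=\sum_\nu[\mathcal K_{\mathbb Q}:IC_\nu^{\mathbb Q}]\,d_{\nu\lambda}.\tag{3.3}
$$
We shall prove that $[\mathcal K_k:IC_\lambda^k]\ne[\mathcal K_{\mathbb Q}:IC_\lambda^{\mathbb Q}]$. By (3.3), this forces $d_{\nu\lambda}\ne0$ for some $\nu\ne\lambda$. Theorem 2.4 and (3.1) then finish the proof.

We first reduce to a local system. The functor $\sigma^*[\dim S]$ takes $IC_\lambda^\Lambda$ to the skyscraper sheaf $\delta_0$. It takes every other $IC_\nu^\Lambda$ to a sum of simple perverse sheaves with support of positive dimension. All these sheaves are conic.

The suitably shifted Fourier–Sato transform is an equivalence between conic perverse sheaves on $S$ and on $S^*$, and it takes $\delta_0$ to the shifted constant sheaf [KS, §3.7 and §10.3]. Restriction to a dense Zariski open set $U\subseteq S^*$ is exact and sends a simple perverse sheaf to a simple one or to zero. A nonzero restriction determines the simple sheaf. Consequently, for small enough $U$ and up to a sign independent of $\Lambda$, the number $[\mathcal K_\Lambda:IC_\lambda^\Lambda]$ is the multiplicity of the trivial local system in the restriction to $U$ of the transform of $\sigma^*\mathcal K_\Lambda$.

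We now compute that restriction. Partition $Z$ into $Z_0$ and finitely many further locally closed sets $Z_i$, on each of which $\dim N_{\mathcal A}$ is constant. Over $Z_i$, the spaces $N_{\mathcal A}$ form a subbundle $\mathcal N_i\subseteq S\times Z_i$. By Lemma 3.2, the class of $\sigma^*\mathcal K_\Lambda$ is the sum of the $!$-pushforwards to $S$ of the constant sheaves on the $\mathcal N_i$.

The transform of the $i$-th term is the $!$-pushforward to $S^*$ of the constant sheaf on $\mathcal N_i^\perp$, up to an even shift [KS, §3.7]. For $i\ne0$, the hypothesis says that $\mathcal N_i^\perp$ has empty general fibre over $S^*$. So these terms vanish on $U$, after shrinking $U$. Shrinking further, $\mathcal N_0^\perp$ restricts to a covering of $U$ of degree $e$. This covering is connected, because $\mathcal N_0^\perp$ is irreducible.

The local system in question is therefore the permutation module $\Lambda[\Omega_\phi]$ of a transitive action. Over $\mathbb Q$ it contains the trivial module exactly once. Over $k$ it contains it at least twice. Indeed, $p$ divides $e$, so the line of constant functions lies in the kernel of the summation map. ∎

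**Remark 3.4.** Take case (A) with $v=1$ and $\mathcal A\cong\mathcal O(-t)$. Then $\phi$ is a binary form of degree $m-2$, and $e=\binom{m-2}{t}$ counts its divisors of degree $t$. This recovers the known exceptional primes for $SL_2$.

## 4 Fibonacci numbers in type $\tilde D_5$

In this section we work in case (D), with $v\ge4$. Let $M_d$ be the variety of maps of degree $d$ from $\mathbb P^1$ to the Grassmannian of rank two quotients of $V$. It is smooth and irreducible, of dimension $vd+2v-4$.

A point of $M_d$ is a quotient bundle $V\otimes\mathcal O\to\mathcal Q$. It defines a surjection $\omega:\Lambda^2V\otimes\mathcal O\to\det\mathcal Q\cong\mathcal O(d)$, up to a scalar. This embeds $M_d$ in the projective space of lines in $\Lambda^2V^*\otimes H^0(\mathcal O(d))$. Let $K_d$ be the closure of the image. By the Plücker relations, every point of $K_d\setminus M_d$ has the form $f\omega'$, where $\omega'\in M_{d'}$ for some $d'<d$ and $f$ is a binary form.

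We use the following result of Ravi, Rosenthal and Wang [RRW]; see also [Sot].

**Theorem 4.1.** *The degree $e_v(d)$ of $K_d$ is the number of walks of length $vd+2v-4$ on the path with vertices $1,\dots,v-1$ that start at $1$ and end at $1$ for $d$ even, or at $v-1$ for $d$ odd.*

In those references the walks appear as saturated chains of pairs $(i,j)$ with $0<j-i<v$. The corresponding vertex is $j-i$.

**Theorem 4.2.** *Let $m=(v-1)d+2v-3$, and let $p>2v-2$ be a prime dividing $e_v(d)$. Then the tilting module $T((pm-2v+2)\varpi_v)$ for $\mathrm{Spin}_{2v}$ does not have quantum character. Moreover, $p$ is exceptional for an element of length $\binom v2(m-1)$ in type $\tilde D_v$.*

*Proof.* Let $Z$ consist of all subsheaves of $V\otimes\mathcal O$ of rank $v-2$ and degree $-d$. Let $Z_0\cong M_d$ be the open set of subbundles. The choice of $m$ gives $d<m$, $a\ge2d$ and
$$
d+a+1=\dim M_d.\tag{4.1}
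$$

Let $\mathcal A$ be a subbundle of rank $v-2$ and degree $-d'$, with $d'\le d$, and let $\omega\in M_{d'}$ be the corresponding point. We have an exact sequence
$$
0\to\mathrm{Sym}^2\mathcal A\to\mathcal A\otimes V\to\Lambda^2V\otimes\mathcal O\xrightarrow{\ \omega\ }\mathcal O(d')\to0.
$$
All summands of the first two terms have degree at least $-2d$. After twisting by $\mathcal O(a)$, those terms have no $H^1$, so the sequence stays exact on global sections. By (3.2),
$$
N_{\mathcal A}^\perp=\{\phi\in S^*:\omega(\phi)=0\},\qquad\operatorname{codim}N_{\mathcal A}^\perp=d'+a+1.\tag{4.2}
$$

For $d'<d$ we have $\dim M_{d'}-(d'+a+1)=(v-1)(d'-d)<0$. Hence a general $\phi$ is annihilated by no point of $M_{d'}$. This has two consequences for general $\phi$.

First, $\Omega_\phi\subseteq Z_0$. Indeed, $N_{\mathcal A}^\perp$ is contained in the corresponding space for the saturation of $\mathcal A$.

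Second, the $d+a+1$ linear equations $\omega(\phi)=0$ have no solution on $K_d\setminus M_d$. Their solution set on $K_d$ is therefore $\Omega_\phi$. It is nonempty by (4.1).

By (4.1) and (4.2), the incidence variety $\{(\phi,\omega)\in S^*\times M_d:\omega(\phi)=0\}$ is a vector bundle over $M_d$ whose total dimension is $\dim S^*$. We have just seen that it dominates $S^*$. Its general fibre is thus finite and reduced. So the linear equations cut $K_d$ transversally, and Bézout's theorem gives $|\Omega_\phi|=e_v(d)$. Now apply Theorem 3.3. ∎

*Proof of Theorem 1.1.* Consider walks starting at $1$ on the path with four vertices. By induction, the numbers of walks ending at the four vertices are
$$
(F_{2l-1},0,F_{2l},0)\ \text{ in length }2l,\qquad(0,F_{2l+1},0,F_{2l})\ \text{ in length }2l+1,
$$
for $l\ge1$. Hence $e_5(d)=F_{5d+5}$. Apply Theorem 4.2 with $v=5$ and $d=n-1$. Then $m=4n+3$ and the length is $10(m-1)=40n+20$. ∎

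*Proof of Corollary 1.2.* When $P(n)>7$, Theorem 1.1 gives $\beta(40n+20)\ge P(n)$. It also gives a tilting module without quantum character, of height $(4n+3)p-1$, for $p=P(n)$.

Stewart [St] proved that $P(n)>n\exp\big(\log n/(104\log\log n)\big)$ for large $n$. This gives a), and shows that $P(n)\to\infty$.

The first assertion of b) is now immediate. For the second, the hypothesis forces $(4n+3)p>p^{1+\varepsilon}$ for $p=P(n)$ and $n$ large.

For c), take $p=F_n$. Then $\log p\sim\gamma n$ with $\gamma=\log\frac{1+\sqrt5}2>0.48$. It remains to note that $40/\gamma<84$ and $4/\gamma<9$. ∎

**Remark 4.3.** Diagonalizing the adjacency matrix of the path with five vertices gives $e_6(d)=(3^{3d+3}+(-1)^d)/2$. Take $d=2n-1$. Then every prime $p>10$ dividing $3^n-1$ is exceptional in type $\tilde D_6$, in length $150n+45$.

## 5 Binomial sums in type $\tilde A_5$

We finally turn to case (A), with $v=5$. Here $S^*=H^0(V(a))$ and $N_{\mathcal A}^\perp=H^0(\mathcal A(a))$.

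Let $R_d$ be the Quot scheme of subsheaves $\mathcal B\subseteq V\otimes\mathcal O$ of rank two and degree $-d$. It is smooth and projective, of dimension $5d+6$. For $t\ge0$, let $\mathcal F_t$ be the vector bundle on $R_d$ with fibre $H^0(\mathcal B^*(t))$. Its rank is $2t+d+2$. The next lemma follows the standard localization argument for Vafa–Intriligator formulas, as in [MO].

**Lemma 5.1.** *We have $\int_{R_d}c_{5d+6}(\mathcal F_t)=H_d(t)$. This polynomial has degree $5d+6$ and leading coefficient $F_{5d+5}/(5d+6)!$.*

*Proof.* Let the diagonal torus act on $V^*$ with weights $\tau_1,\dots,\tau_5$, and put $g(w)=\prod_l(w-\tau_l)$. A fixed component of $R_d$ is a product $\mathbb P^{d_1}\times\mathbb P^{d_2}$ with $d_1+d_2=d$. On it, $\mathcal B$ is the sum of subsheaves $\mathcal O(-D_1)$ and $\mathcal O(-D_2)$ of two distinct coordinate lines, with indices $l_1,l_2$.

Let $w_s$ be the sum of $\tau_{l_s}$ and the hyperplane class of $\mathbb P^{d_s}$. The total Chern class of $\mathcal F_t$ restricts to $\prod_s(1+w_s)^{t+d_s+1}$. The tangent bundle has class $\chi(\mathcal B,V\otimes\mathcal O)-\chi(\mathcal B,\mathcal B)$. The two mixed terms of $\chi(\mathcal B,\mathcal B)$ contribute
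$$
(w_1-w_2)^{d_1-d_2+1}(w_2-w_1)^{d_2-d_1+1}=(-1)^{d+1}(w_1-w_2)^2.
$$
So the contribution of the component to $\int c(\mathcal F_t)$ is
$$
(-1)^{d+1}\operatorname*{Res}_{w_1=\tau_{l_1}}\ \operatorname*{Res}_{w_2=\tau_{l_2}}\ (w_1-w_2)^2\prod_{s=1}^2\frac{(1+w_s)^{t+d_s+1}}{g(w_s)^{d_s+1}}.\tag{5.1}
$$

For $l_1=l_2$, the sum of (5.1) over $d_1+d_2=d$ vanishes. To see this, note that for any polynomial $f$,
$$
\sum_{i\ge0}q^i\operatorname*{Res}_{w=\tau_l}\frac{f(w)(1+w)^i}{g(w)^{i+1}}=\frac{f(w^*)}{g'(w^*)-q},
$$
where $w^*$ is the root of $g(w)=q(1+w)$ near $\tau_l$. Applied in both variables, this produces the factor $(w^*-w^*)^2$.

We may therefore sum (5.1) over all ordered pairs $(l_1,l_2)$ and divide by two. The result is a polynomial in the $\tau_l$. Setting them equal to zero gives
$$
\frac{(-1)^{d+1}}2\sum_{d_1+d_2=d}\big[w_1^{5d_1+4}w_2^{5d_2+4}\big]\,(w_1-w_2)^2\prod_s(1+w_s)^{t+d_s+1}.
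$$
Expanding the square yields (1.1).

For a point $z\in\mathbb P^1$ we have $[\mathcal F_{t+1}]-[\mathcal F_t]=[\mathcal B^*|_z]$. Hence the top term in $t$ of $c_{5d+6}(\mathcal F_t)$ is $t^{5d+6}c_1(\mathcal B^*|_z)^{5d+6}/(5d+6)!$. The class $c_1(\mathcal B^*|_z)$ is the pullback of the hyperplane class under the birational Plücker map $R_d\to K_d$, where $K_d$ is formed from $V^*$. Its top power is $e_5(d)=F_{5d+5}$. ∎

From now on, let $t\ge2d+3$ and $m=2t+4d+9$, so that $a=2t+4d+7$. Write $\mathcal B_n=\mathcal O(-\lfloor n/2\rfloor)\oplus\mathcal O(-\lceil n/2\rceil)$. Let $Z$ be the set of subsheaves of $V\otimes\mathcal O$ isomorphic to $\mathcal B_d\oplus\mathcal B_{t-d}$, and let $Z_0$ be the subset of subbundles.

The set $Z_0$ is nonempty, since a globally generated bundle of rank four on a curve is generated by five sections. The bound on $t$ ensures that each summand of $\mathcal B_d$ has larger degree than each summand of $\mathcal B_{t-d}$. Thus $\mathcal B_d$ is the only subsheaf of $\mathcal B_d\oplus\mathcal B_{t-d}$ of rank two and degree $-d$.

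**Lemma 5.2.** *The variety $Z_0$ is irreducible of dimension $a+t+1$. Let $\phi\in S^*$ be general. Let $\mathcal A\subseteq V\otimes\mathcal O$ be a subbundle of rank four and degree at least $-t$, which contains a rank two subsheaf of degree $-d$ and satisfies $\phi\in H^0(\mathcal A(a))$. Then $\mathcal A\in Z_0$.*

*Proof.* Write $\mathcal A\cong\bigoplus_i\mathcal O(-j_i)$ with $j_1\le\dots\le j_4$. Put $t'=\sum_ij_i\le t$ and $d'=j_1+j_2\le d$. The subbundles of this type form an irreducible variety of dimension
$$
\dim\mathrm{Hom}(\mathcal A,V\otimes\mathcal O)-\dim\mathrm{End}(\mathcal A)=5t'+4-\dim\mathrm{Ext}^1(\mathcal A,\mathcal A).
$$
Moreover,
$$
\dim\mathrm{Ext}^1(\mathcal A,\mathcal A)=\sum_{i<l}\max(j_l-j_i-1,0)\ \ge\sum_{i\le2<l}(j_l-j_i-1)=2t'-4d'-4.
$$
The subspace $H^0(\mathcal A(a))\subseteq S^*$ has codimension $a+t'+1$. So the dimension of the family, minus this codimension, is at most
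$$
2t'+4d'+7-a=2(t'-t)+4(d'-d)\le0.
$$
Equality throughout holds exactly when $t'=t$, $d'=d$, $j_2-j_1\le1$ and $j_4-j_3\le1$. This is the type of $Z_0$. For each of the finitely many other types, the spaces $H^0(\mathcal A(a))$ miss a general $\phi$. ∎

*Proof of Theorem 1.3.* Let $\phi$ be general. Applying Lemma 5.2 to saturations shows that $\Omega_\phi\subseteq Z_0$. On $Z_0$, the space $N_{\mathcal A}^\perp$ has constant codimension $a+t+1=\dim Z_0$. Hence $\Omega_\phi$ is finite. It remains to count it.

Let $\mathbb P$ be the projective space of nonzero maps $\theta:V\otimes\mathcal O\to\mathcal O(t)$. It has dimension $5t+4$. On $R_d\times\mathbb P$, consider the bundle
$$
\big(\mathcal F_t\oplus H^0(\mathcal O(a+t))\big)\otimes\mathcal O_{\mathbb P}(1),
$$
with the section $(\theta|_{\mathcal B},\theta(\phi))$. Its rank is $5t+5d+10$, which is the dimension of the base.

At a zero of this section, the subbundle $\ker\theta$ satisfies the hypotheses of Lemma 5.2, so it lies in $Z_0$. Then $\theta$ is surjective, and $\mathcal B$ is the distinguished subbundle of $\ker\theta$. The zeros are thus in bijection with $\Omega_\phi$.

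There is at least one zero. The locus $\theta|_{\mathcal B}=0$ has closed image in $\mathbb P$. This image contains a copy of $Z_0$, of dimension $a+t+1$, and $\theta(\phi)=0$ consists of $a+t+1$ linear equations.

The zeros are transverse. Where $\mathcal B$ is a subbundle, the map $H^0(V^*(t))\to H^0(\mathcal B^*(t))$ is surjective, because $t\ge d$. So there the equation $\theta|_{\mathcal B}=0$ cuts out a smooth variety transversally. Where moreover $\theta$ is surjective, the map $\phi\mapsto\theta(\phi)$ is surjective, because $a\ge t$. Bertini's theorem then applies to the remaining equation.

Consequently $|\Omega_\phi|$ is positive and equals the Euler number of the bundle. Integrating over $\mathbb P$ and using Lemma 5.1, we obtain
$$
|\Omega_\phi|=\int_{R_d}c_{5d+6}(\mathcal F_t)=H_d(t).
$$
Theorem 3.3 now gives the result. ∎

The Fibonacci leading coefficient has the following unconditional consequence.

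**Corollary 5.3.** *For every $c>0$ there are infinitely many primes $p$ for which Theorem 1.3 applies with $m<cp$.*

*Proof.* By [St], we may choose an even $d$ such that $F_{5d+5}$ has a prime factor $\ell>\max(5d+6,3/c)$. In (1.1) with $t=2d+2$, only the first product with $i=j$ survives, so $H_d(2d+2)=1$. Hence the integer polynomial $(5d+6)!\,H_d$ is nonzero modulo $\ell$, while its leading coefficient is divisible by $\ell$. It therefore has a primitive irreducible factor $f$ whose leading coefficient is a positive multiple of $\ell$.

If $f$ is linear, Dirichlet's theorem gives infinitely many primes $p=f(t)\ge\ell t-O(1)$. If $f$ is not linear, Nagell's theorem [Na] gives infinitely many primes $p$ dividing values $f(t)$, with $p/t$ arbitrarily large. In either case, for all but finitely many of these primes, we have $p\mid H_d(t)$, $t\ge2d+3$ and $m=2t+4d+9<cp$. ∎

Thus James's conjecture fails for the trivial module and partitions with at most six rows, in blocks whose weight is an arbitrarily small fraction of $p$. We expect the numbers $H_d(t)$ to have prime factors of exponential size in $d$ when $t$ grows linearly with $d$, but we do not prove this.
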